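# Chaotic beating for all times for the quintic nonlinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the equation
$$i\partial_tu+\partial_x^2u=\pm\nu|u|^4u,\qquad x\in\mathbb S^1,\quad 0<\nu\ll1 .$$
Grébert and Thomann found solutions in which four resonant Fourier modes exchange energy periodically up to time $\nu^{-3/2}$, and Haus and Procesi found quasi-periodic ones. We prove that, for every resonant set and every small $\nu$, the exchange can continue for all times in a chaotic order. The energy moves in regularly spaced pulses towards one pair of modes or the other, and the orders which occur have entropy arbitrarily close to $\log2$. We also prove that almost every regular beating is stable in $H^1$ for exponentially long times.

## 1. Introduction

### 1.1. General introduction

Let $\mathbb S^1=\mathbb R/2\pi\mathbb Z$, and let $u=\sum_ju_j(t)e^{ijx}$ solve
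$$i\partial_tu+\partial_x^2u=\pm\nu|u|^4u,\qquad (t,x)\in\mathbb R\times\mathbb S^1.\tag{1.1}$$
The actions $|u_j|^2$ are constant when $\nu=0$. For small $\nu>0$ they remain almost constant on the KAM tori of Liang–You [LY] and Bernier–Procesi [BP]. Resonances can nevertheless move them on the time scale $\nu^{-1}$. Following [GT], we call *resonant* a set $\mathcal A=\{a_1,a_2,b_1,b_2\}$ with
$$a_2=n,\quad b_1=n+k,\quad a_1=n+3k,\quad b_2=n+4k,\qquad n\in\mathbb Z,\ k\in\mathbb Z\setminus\{0\}.$$

Grébert and Thomann [GT] constructed solutions concentrated on $\mathcal A$ such that
$$|u_{a_1}|^2=2|u_{a_2}|^2=K_\star(\nu t),\qquad |u_{b_1}|^2=2|u_{b_2}|^2=1-K_\star(\nu t),$$
up to a remainder $O(\nu^{1/4}+\nu^{3/2}t)$, for $0\le t\le\nu^{-3/2}$. Here $K_\star$ is a periodic motion of a pendulum, which goes below $1/4$ and above $3/4$. Haus and Thomann [HT] treated unions of resonant sets. Haus and Procesi [HP] reached infinite times: for a Cantor set of parameters, the beating persists as a reducible quasi-periodic solution. All these motions are regular.

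Irregular exchanges were obtained by Giuliani, Guardia, Martin and Pasquali [GGMP] for the wave, beam and Hartree equations on $\mathbb T^2$, on long but finite time intervals. They come from a horseshoe of the resonant normal form. As these authors point out, such a horseshoe has infinitely many elliptic normal directions, so there is no general reason for it to persist in the full equation.

Here we split the separatrices of the pendulum of [GT], and we show that almost all the entropy so created survives in (1.1) for all times.

### 1.2. The main results

The separatrices have the profiles $\frac12\pm\beta$, where
$$\beta(s)=\Big(\frac{12}{69+7\sqrt{105}\,\cosh(3\sqrt6\,s)}\Big)^{1/2},\qquad \beta(0)=0.292\ldots$$

**Theorem 1.1.** *There are absolute constants $C_0,\varepsilon_0>0$ with the following property. Let $\mathcal A$ be a resonant set, $0<\varepsilon\le\varepsilon_0$ and $0<\nu\le\varepsilon^{C_0}$. Then there exist $\tau\in[\varepsilon^{-1},\varepsilon^{-C_0}]$ and a closed shift-invariant set $\Sigma\subset\{-1,1\}^{\mathbb Z}$, of topological entropy at least $(1-\varepsilon)\log2$, such that the following holds.*

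*For every $\sigma\in\Sigma$ there are numbers $s_i=i\tau+O(1)$ and a global solution*
$$u(t,x)=\sum_{j\in\mathcal A}u_j(t)e^{ijx}+\varepsilon\,q(t,x)$$
*of (1.1) which satisfies, for all $t\in\mathbb R$,*
$$|u_{a_1}(t)|^2,\ 2|u_{a_2}(t)|^2=K_\sigma(\nu t)+O(\varepsilon),\qquad |u_{b_1}(t)|^2,\ 2|u_{b_2}(t)|^2=1-K_\sigma(\nu t)+O(\varepsilon),$$
*where*
$$K_\sigma(s)=\frac12+\sum_{i\in\mathbb Z}\sigma_i\,\beta(s-s_i).$$
*The implied constants are absolute, and $\sup_t\|q(t)\|_{H^r}\le C(r,\mathcal A)$ for every $r$.*

*Moreover, for infinitely many $p$, at least $2^{(1-\varepsilon)p}$ sequences of period $2p$ are realized by solutions whose actions are all exactly periodic in time.*

Thus the $i$-th pulse takes $|u_{a_1}|^2$ above $3/4$ if $\sigma_i=1$, and below $1/4$ if $\sigma_i=-1$. No value of $\nu$ is excluded. The choice $\varepsilon=\nu^{1/C_0}$ makes the remainder a power of $\nu$. For fixed $\varepsilon$, the solutions lie in a compact invariant subset of $C^\infty$ on which the flow has topological entropy at least $c\nu$.

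A subshift on two symbols with positive entropy admits a set of positive density on which every pattern occurs [W, Chapter 8]. The directions of the pulses can therefore be prescribed arbitrarily on a fixed set of indices of positive density. We do not prove that $\Sigma$ can be taken to be the full shift.

The second result concerns the regular beating. It applies to data with exactly four modes and to their perturbations. The beating orbits of [GT] fill four-dimensional invariant tori of the resonant system on $\mathbb C^{\mathcal A}$. Varying slightly the three linear integrals of this system gives a connected four-parameter family, which we call the *beating tori*.

**Theorem 1.2.** *For almost every beating torus $\mathcal T$ there are $c,C>0$ with the following property. Let $\nu^{1/3}\le\eta\le c$, and let $u(0)$ have Fourier support in $n+k\mathbb Z$ and satisfy $\operatorname{dist}_{H^1}(u(0),\mathcal T)\le\eta$. Then*
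$$\operatorname{dist}_{H^1}(u(t),\mathcal T)\le C\eta\qquad\text{for }|t|\le\nu^{-1}\exp(\eta^{-1/20}).$$

To prove Theorem 1.1 we add three small modes to $\mathcal A$ and apply Melnikov's method to the resonant system, as is done in [GGMP] for other equations. This yields many orbit segments whose ends are fixed by time reversal. By the pigeonhole principle, many of them have almost the same ends and the same linearization, and we concatenate these. The number of segments is a prime, chosen so as to avoid resonances with the elliptic directions. The operation is then repeated at all scales, with a summable loss of entropy.

The pigeonhole idea comes from Katok's construction of horseshoes [K]. Our treatment of high frequencies is a simple case of the reduction in decreasing orders used in KAM theory [BBM]. In finite dimension, reversibility was used to obtain entropy in the presence of a neutral direction in [HLT].

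### 1.3. Plan of the paper

Section 2 selects the additional modes. Section 3 compares (1.1) with its resonant normal form, and Section 4 studies the resulting seven-mode model. Section 5 contains the concatenation scheme. The theorems are proved in Section 6.

If $v$ solves (1.1) with parameter $\nu/k^2$, then $e^{i(nx-n^2t)}v(k^2t,k(x-2nt))$ solves it with parameter $\nu$. We may therefore assume that
$$\mathcal A=\{0,1,3,4\},$$
and we use the letters $n,k$ freely from now on.

## 2. Preliminaries: Arithmetic

A *resonance* is a pair of triples with the same sum and the same sum of squares. It is *trivial* if the triples agree up to order. We use the following facts from [GT, Section 2 and Appendix B].

**Lemma 2.1.** *The triples of a nontrivial resonance are disjoint. If one triple and one further entry of a resonance of rational numbers lie in $\mathcal A$, then all entries do. The nontrivial integer resonances with at least four entries in $\mathcal A$ are*
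$$(0,3,3)\sim(1,1,4),\qquad(3,4,-1)\sim(0,1,5),\qquad(4,4,-2)\sim(0,0,6).$$

**Lemma 2.2.** *There is an integer $k$ such that $\Lambda=\mathcal A\cup k\mathcal A$ has seven elements and the following properties.*

1. *The nontrivial resonances in $\Lambda$ are $(0,3,3)\sim(1,1,4)$ and its multiple by $k$.*
2. *If one triple and one further entry of an integer resonance lie in $\Lambda$, then all entries do.*
3. *There are finitely many nontrivial resonances $(j_1,j_2,p)\sim(l_1,l_2,p')$ with $j_i,l_i\in\Lambda$ and $p,p'\in\mathbb Z\setminus\Lambda$, and their pairs $\{p,p'\}$ are disjoint. Apart from the two in Lemma 2.1, each has at least two entries in $\{k,3k,4k\}$.*

*Proof.* We take $k$ large and prime to $210$. A resonance in $\Lambda$ is then an identity in $k$. Writing its entries as $x_i+y_ik$, both $(x_i)$ and $(y_i)$ are resonances in $\mathcal A$. Since $x_iy_i=0$, this gives (1).

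In (2), the remaining entries satisfy $p_1+p_2=x+yk$ and $p_1^2+p_2^2=X+Yk^2$, with $(x,y,X,Y)$ in a fixed finite set. Hence $2(X+Yk^2)-(x+yk)^2$ is a square. By Hilbert's irreducibility theorem, for $k$ outside a set of density zero this forces it to be the square of a polynomial in $k$. Then $p_i=x_i+y_ik$ with rational $x_i,y_i$, and the resonance is an identity in $k$. Lemma 2.1 gives $x_i,y_i\in\mathcal A$. The coefficient of $k$ in the quadratic relation gives $x_1y_1+x_2y_2=0$. Both terms are nonnegative, so $p_1,p_2\in\Lambda$.

In (3) we have
$$p'-p=x+yk\ne0,\qquad p'^2-p^2=X+Yk^2 .$$
If the four inner entries lie in $\mathcal A$, we obtain the pairs $\{-1,5\}$ and $\{-2,6\}$. If they lie in $k\mathcal A$, the denominators of $p/k,p'/k$ divide $2y$, where $|y|\le8$. These numbers are thus integers, and we obtain $k$ times the same pairs.

Otherwise both $\{1,3,4\}$ and $k\{1,3,4\}$ contribute entries. If $y=0$, the resonance is $(4k,a,p)\sim(k,3k,p+a)$, with $p=3k^2/a$ and $a\in\{1,3\}$.

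Suppose $y\neq0$. Then $x+yk$ divides $Xy^2+Yx^2$, which must vanish since $k$ is large. The case $x=0$ would come from $4=1+3$, for which $X\ne0$. Thus $X/x^2=-Y/y^2$. The modulus of such a ratio is $1$ for one entry, less than $1$ for two entries on the same side, and more than $1$ for two entries on opposite sides. One entry of each kind would put $0$ in both triples. One entry against three would require $a^2+b^2-c^2=(a+b-c)^2$, that is $c\in\{a,b\}$. Both contradict disjointness.

So there are two entries of each kind, and only two forms are possible:
$$(a,kb,\ b+ka)\sim(b,ka,\ a+kb),$$
$$\big(a,b,\ -h+k(a'+b'-h')\big)\sim\big(ka',kb',\ a+b-h-kh'\big).$$
Here $a,b,a',b'\in\{1,3,4\}$, $h=ab/(a+b)$ and $h'=a'b'/(a'+b')$. Each of $h$ and $a+b-h$ determines $\{a,b\}$. All the outer entries found are therefore distinct polynomials in $k$, and they are distinct numbers for large $k$. ∎

We fix such a $k$ and regard it as an absolute constant.

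## 3. The normal form

### 3.1. Hamiltonian formulation

We let $\nu$ have either sign. After multiplying $u$ by a time-dependent phase, (1.1) becomes
$$i\partial_tu+\partial_x^2u=\nu(|u|^4-\mu/3)u,\tag{3.1}$$
where $\mu\in[0,1]$ will be chosen later. In the slow time $s=\nu t/3$, the resonant system is
$$i\dot\xi_j=\frac{\partial Z}{\partial\bar\xi_j}-\mu\xi_j,\qquad Z=\sum_{(j_1,j_2,j_3)\sim(l_1,l_2,l_3)}\xi_{j_1}\xi_{j_2}\xi_{j_3}\bar\xi_{l_1}\bar\xi_{l_2}\bar\xi_{l_3}.\tag{3.2}$$
Both equations are reversed by the involution $\mathsf R$ which conjugates every Fourier coefficient. We call $u$ *real* if $\mathsf Ru=u$.

Let $\mathcal X_\rho$ be the algebra with norm $|u|_\rho=\sum e^{\rho|j|}|u_j|$. Fix $B\geq 3+\sum_{j\in\Lambda}e^{2|j|}$, and let $\mathcal B_\rho$ be the ball of radius $B$ in $\mathcal X_\rho$, for $1\le\rho\le2$. Fix a small $s_0>0$, and choose $t_\nu\in2\pi\mathbb Z$ with $\nu t_\nu/3=s_0+O(\nu)$.

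Let $\Phi_\nu$ be the flow of (3.1) at time $t_\nu$, and $\Phi_0$ the flow of (3.2) at time $s_0$. These maps are defined and symplectic on $\mathcal B_\rho$. Their differentials, and the inverses of these, are bounded and Lipschitz in $u$, as operators on $\mathcal X_\rho$ and on $L^2$. All bounds are uniform in $\nu,\mu,\rho$.

**Lemma 3.1.** *On $\mathcal B_\rho$ we have $\Phi_\nu-\Phi_0=O(\nu)$. Also $D\Phi_\nu-D\Phi_0=O(\nu)$ as operators on $\mathcal X_\rho$ and on $L^2$. At intermediate times, $e^{-it\partial_x^2}u(t)=\xi(\nu t/3)+O(\nu)$.*

*Proof.* The function $w=e^{-it\partial_x^2}u$ solves $\partial_tw=\nu f(t,w)$. Here $f$ is a bounded polynomial in $w$, it is $2\pi$-periodic in $t$, and its mean is one third of the field (3.2). The mean-zero part of $f$ has a bounded primitive in $t$. Integrate this part by parts in Duhamel's formula and apply Gronwall's lemma. The same argument applies to the linearized equation in either space. ∎

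### 3.2. The high frequencies

**Lemma 3.2.** *Let $\kappa\ge2$. There are bounded functions $\vartheta_0,\dots,\vartheta_\kappa$ on $\mathcal B_\rho$, with $\vartheta_0$ real and $\vartheta_1=0$, such that the following holds for $N\ge N_\kappa$. Put*
$$\rho'=\rho-1/\log N,\qquad |v|_*=\sum e^{\rho'\max(|j|,N)}|v_j| .$$
*There are real-linear operators $Q(u),\Delta(u)$ such that $Q(\mathsf Ru)=\mathsf RQ(u)\mathsf R$ and, in the operator norms of both $L^2$ and $|\cdot|_*$,*
$$\|Q(u)-1\|\le\tfrac12,\qquad\|Q(u)-Q(u')\|\le|u-u'|_\rho,$$
$$\|Q(\Phi_\nu u)^{-1}D\Phi_\nu(u)Q(u)-\Delta(u)\|\le N^{-\kappa}.$$
*The operator $\Delta(u)$ is the direct sum of an operator on the modes $|j|\le N$ and of the multiplier $\exp(-i\sum_l\vartheta_l(u)j^{-l})$ on the modes $|j|>N$.*

*Proof.* The linearized equation is $iv_t+v_{xx}=\nu(Vv+W\bar v)$, with $V=3|u|^4-\mu/3$ and $W=2|u|^2u^2$. It is solved by $v=z\,\mathsf ae^{ijx}+\bar z\,\mathsf be^{-ijx}$, where $iz_t=(j^2+\mathsf c(t))z$, provided that
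$$\begin{aligned}i\mathsf a_t+\mathsf a_{xx}+2ij\mathsf a_x+\mathsf c\mathsf a&=\nu(V\mathsf a+W\bar{\mathsf b}),\\ i\mathsf b_t+\mathsf b_{xx}-2ij\mathsf b_x-(2j^2+\bar{\mathsf c})\mathsf b&=\nu(V\mathsf b+W\bar{\mathsf a}).\end{aligned}$$
Insert
$$\mathsf a=1+\sum_{l=1}^{\kappa+1}\mathsf a_lj^{-l},\qquad \mathsf b=\sum_{l=2}^{\kappa+2}\mathsf b_lj^{-l},\qquad \mathsf c=\sum_{l=0}^\kappa\mathsf c_lj^{-l},$$
where the $\mathsf a_l$ have zero mean in $x$. At order $j^{-l}$, the first equation determines $\mathsf c_l$ and $\mathsf a_{l+1}$, and the second determines $\mathsf b_{l+2}$. In particular $\mathsf c_0=\nu\langle V\rangle$, $2i\partial_x\mathsf a_1=\nu V-\mathsf c_0$, and $\mathsf c_1=\langle2i\mathsf a_1\partial_x\mathsf a_1\rangle=0$.

Eliminate time derivatives using (3.1). Each coefficient becomes $\nu$ times a polynomial in $u,\bar u$ which loses finitely many derivatives. It is thus $O(|\nu|(\log N)^{C_\kappa})$ in $\mathcal X_{\rho'}$, as is its Lipschitz constant. The recursion commutes with time reversal.

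Set $Q(ze^{ijx})=z\mathsf ae^{ijx}+\bar z\mathsf be^{-ijx}$ for $|j|\ge N/2$, and $Q=1$ on the other modes. Set $\vartheta_l=\int_0^{t_\nu}\mathsf c_l\,dt$. Multiplication by a function $f$ has norm at most $|f|_{\rho'}$ in both spaces, which gives the assertions on $Q$.

On the modes $|j|\ge N/2$, the residual of the equation is a finite sum of Fourier multipliers $j^{-l}$, $l>\kappa$, followed by such multiplications. Since $e^{-ij^2t_\nu}=1$, Duhamel's formula shows that the conjugated operator acts on these modes as the stated multiplier, up to $O(N^{-\kappa-1}(\log N)^{C_\kappa})$.

Finally, the conjugated operator is bounded on $\mathcal X_{\rho'}$. Its block from $|j|<N/2$ to $|j|>N$ is therefore $O(e^{-cN})$ in both norms. ∎

### 3.3. The resonant system near the modes of $\Lambda$

Write $I_j=|\xi_j|^2$ and $J=\sum I_j$. By [GT, Section 3], the trivial resonances contribute
$$Z^i=6J^3-9J\sum I_j^2+4\sum I_j^3 .$$
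By Lemma 2.2, the space $\mathbb C^\Lambda$ is invariant under (3.2). Along a solution in $\mathbb C^\Lambda$, the linearized equation is a direct sum of the following blocks.

* There is one *internal* block, on $\mathbb C^\Lambda$.
* For each pair $\{p,p'\}$ of Lemma 2.2(3) there is a block
$$i\dot v_p=(\Omega-\mu)v_p+\mathfrak mv_{p'},\qquad i\dot v_{p'}=(\Omega-\mu)v_{p'}+\bar{\mathfrak m}v_p.\tag{3.3}$$
* Every other mode satisfies $i\dot v_p=(\Omega-\mu)v_p$.

Here $\Omega=18J^2-9\sum I_j^2$ and $\mathfrak m=d\,\xi_{l_1}\xi_{l_2}\bar\xi_{j_1}\bar\xi_{j_2}$. The integer $d\le36$ counts the orderings of the two triples.

Let $\chi=\arg\mathfrak m$. The substitution $(v_p,v_{p'})=(e^{i\chi/2}w_1,e^{-i\chi/2}w_2)$ turns (3.3) into
$$i\dot w=\mathcal Hw,\qquad\mathcal H=\Omega-\mu+\begin{pmatrix}\dot\chi/2&|\mathfrak m|\\|\mathfrak m|&-\dot\chi/2\end{pmatrix}.\tag{3.4}$$

## 4. The model equation

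In this section $\mu=0$. With $\xi_j=\sqrt{I_j}e^{-i\theta_j}$, the system on $\mathbb C^\Lambda$ is $\dot\theta=\partial_IZ$, $\dot I=-\partial_\theta Z$, where
$$Z=Z^i+18I_1I_3\sqrt{I_0I_4}\cos\psi+Z',\qquad Z'=18I_kI_{3k}\sqrt{I_0I_{4k}}\cos\psi',$$
$$\psi=r\cdot\theta=\theta_0+2\theta_3-2\theta_1-\theta_4,\qquad\psi'=r'\cdot\theta=\theta_0+2\theta_{3k}-2\theta_k-\theta_{4k}.$$
We use the angles $(\psi,\psi',\theta_0,\theta_1,\theta_3,\theta_k,\theta_{3k})$. The last five are cyclic, and we call their translations *rotations*. Their momenta and $Z$ are six commuting integrals $F_1,\dots,F_6$. Fixing the momenta and dividing by rotations gives the *reduced system*, which has two degrees of freedom.

Order the modes as $0,1,3,4,k,3k,4k$, and write
$$I=I^*+\tfrac y2r+\delta^2\iota,\qquad I^*=(\tfrac14,\tfrac12,\tfrac12,\tfrac14,0,0,0),$$
where $\iota_3=0$ and $\iota$ is near $\iota^0=(0,0,0,0,1,1,1)$. In the variables $(y,\iota,\theta)$ the vector field is analytic up to $\delta=0$, and $Z'$ contributes $O(\delta^3)$ to it.

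### 4.1. The pendulum

For $\delta=0$ we recover the pendulum of [GT]. With $p=\frac14-y^2$,
$$Z=\text{const}+\tfrac{81}4p+9p^{3/2}\cos\psi,\qquad\dot y=18p^{3/2}\sin\psi .$$
The point $(y,\psi)=(0,\pi)$ is a saddle. On its level set $4p^{3/2}\cos\psi=9y^2-\frac12$, so that
$$\dot y^2=\tfrac{81}4y^2(6-69y^2-16y^4).$$
Solving for $y^{-2}$ gives the two homoclinic loops $y=\pm\beta(3s)$, on which $\psi(0)=0$. Along them, $\dot\psi'=\dot\theta_0-\Omega=-g(y)$, where
$$g(y)=g_0+6y-3y^2-\frac{63}2\,\frac{y^2}{1+2y},\qquad g_0=\frac{33}4 .$$
Put $\Theta(s)=\int_0^sg(y)\,ds'$ and $f(y)=\sqrt{1+2y}-g(y)/g_0$.

**Lemma 4.1.** *On both loops, $\mathcal I=\int_0^\infty f(y)\cos\Theta\,ds$ is positive.*

*Proof.* Use the variable $t=\frac92\sqrt6\,s$. Then $0.083\le y^2\cosh^2t\le0.09$. For $|y|\le0.3$ we have $|g|\le8.8$, hence $|\Theta|\le0.8t$. Next,
$$f=\frac3{11}y+c(y)y^2,\qquad c(y)=\frac4{11}+\frac{42}{11(1+2y)}-\frac1{1+y+\sqrt{1+2y}} .$$
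We have $3.4\le c\le10$ on $[-0.3,0]$ and $2.2\le c\le10$ on $[0,0.3]$.

Let $t_1=5\pi/8$. On $[0,t_1]$ we have $\cos\Theta\ge\max(0,1-0.32t^2)$. Therefore
$$\int_0^{t_1}\frac{\cos\Theta}{\cosh^2t}\,dt\ge1-0.32\,\frac{\pi^2}{12}\ge0.73,\qquad\int_{t_1}^\infty\frac{dt}{\cosh^2t}\le0.04,\qquad\int_{t_1}^\infty\frac{dt}{\cosh t}\le0.29 .$$
On the lower and the upper loop respectively, $\int_0^\infty f\cos\Theta\,dt$ is thus at least
$$3.4\cdot0.083\cdot0.73-0.036-\tfrac3{11}\cdot0.3\cdot\tfrac\pi2>0.04,$$
$$2.2\cdot0.083\cdot0.73-0.036-\tfrac3{11}\cdot0.3\cdot0.29>0.07 .\qquad∎$$

### 4.2. Splitting of the separatrices

**Proposition 4.2.** *For small $\delta>0$ and $\iota$ near $\iota^0$, the reduced system has a hyperbolic periodic orbit near the saddle, with two transverse homoclinic orbits. Along these, $y=\pm\beta(3s)+O(\delta)$, and the splitting angle is at least $c\delta^5$. All these orbits depend on $(\delta,\iota)$ with any prescribed finite smoothness, up to $\delta=0$.*

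*Proof.* Without $Z'$, the vector $\iota$ is constant and the saddles form a normally hyperbolic cylinder. By [F], this cylinder persists, together with its stable and unstable manifolds and their foliations. They move smoothly, by $O(\delta^3)$.

On the cylinder, $Z=\text{const}+\delta^2(\omega^*\cdot\iota+O(\delta))$, where $\omega^*$ is the value of $\dot\theta$ at the saddle. In the reduced system $\iota$ varies along $r'$, and $\omega^*\cdot r'=-g_0\ne0$. The energy levels in the cylinder are therefore graphs over $\psi'$. These are the periodic orbits.

Let $\mathcal E$ be the difference between $Z-Z'$ and its value at the saddle with the same $\iota$. It is $O(\delta^6)$ on the cylinder. Along a loop with $\psi'(0)=\psi_0'$ we have, to leading order,
$$Z'=c\,\delta^5\operatorname{Re}(e^{-i\psi_0'}\zeta),\qquad \zeta=\sqrt{1+2y}\,e^{i\Theta},\quad c>0 .$$
Conservation of $Z$ and the equation $\delta^2\dot\iota=-r'\partial_{\psi'}Z'$ give, to the same order,
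$$\dot{\mathcal E}=-\dot Z'-g_0\partial_{\psi'}Z'=-c\,\delta^5\operatorname{Re}\big(e^{-i\psi'_0}(\dot\zeta-ig_0\zeta)\big).$$
Since $\zeta-e^{i\Theta}$ tends to zero at both ends,
$$\int_{\mathbb R}(\dot\zeta-ig_0\zeta)\,ds=-ig_0\int_{\mathbb R} fe^{i\Theta}\,ds=-2ig_0\mathcal I .$$
Melnikov's argument now shows that, on the section $\psi=0$, the values of $\mathcal E$ on the unstable and stable manifolds of the cylinder differ by
$$2cg_0\,\delta^5\big(\mathcal I\sin\psi_0'+o(1)\big).$$
This difference is smooth in all variables, so by Taylor's formula its quotient by $\delta^5$ is smooth too.

In the section, an energy level cuts the unstable manifold along a graph over $\psi'_0$, on which $\iota$ is $C^1$-close to a constant. By Lemma 4.1 the quotient has a simple zero on this graph. This is the transverse homoclinic point. ∎

### 4.3. The frequencies

The periodic orbits lift to six-dimensional tori, which are invariant under $\mathsf R$ by uniqueness. We parametrize each torus by linear angles $\varphi\in\mathbb T^6$, corresponding to $(\psi',\theta_0,\theta_1,\theta_3,\theta_k,\theta_{3k})$, so that $\dot\varphi=\omega$ is constant. We put $\varphi=0$ at the real point where these six angles vanish. A change of the global phase is a translation along $e=(0,1,1,1,1,1)$.

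**Lemma 4.3.** *The tori with $\iota$ near $\iota^0$ can be labelled by their frequency $\omega$. Let $\omega$ range over the ball of radius $\delta^3$ around the frequency of the torus $\iota^0$, and let $\partial$ be the derivative in $\omega$ along $e$, at fixed $\varphi$. There is an absolute $c_*>0$ such that, on these tori,*
$$\partial\dot\theta_j=1+O(\delta),\qquad\partial\Omega=1+c_*+O(\delta),\qquad\big|\partial|\mathfrak m|\big|\le\tfrac23c_*+O(\delta),$$
*for every $j\in\Lambda$ and every block (3.3).*

*Proof.* The term $Z'$ changes all these quantities by $O(\delta^3)$ in $C^1$ with respect to $\iota$. It thus changes their derivatives with respect to $I$ by $O(\delta)$, and we may drop it. Then $\dot\theta=\nabla h(I)$, where $h=Z^i-18I_1I_3\sqrt{I_0I_4}$, and the tori are given by $r\cdot\nabla h=0$. We must show that $D^2h(I^*)$ is invertible, and solve $D^2h\,dI=(1,\dots,1)$.

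By homogeneity we work at $4I^*$. The Hessian has the eigenvalue $-42$ on vectors antisymmetric in the modes $1,3$. It has the eigenvalue $-48$ on vectors antisymmetric in $0,4$, and $-108$ on vectors of zero sum in $k,3k,4k$.

On the remaining subspace write $I_1=I_3=a$, $I_0=I_4=b$ and $I_k=I_{3k}=I_{4k}=z$. Then
$$\begin{aligned}\Omega-\dot\theta_1&=24a^2+54ab+54az,\\ \Omega-\dot\theta_0&=9a^2+36ab+24b^2+54bz,\\ \Omega-\dot\theta_k&=18Jz-12z^2 .\end{aligned}$$
At $(a,b,z)=(2,1,0)$ their gradients are $(150,108,108)$, $(72,120,54)$ and $(0,0,108)$. The three differentials agree only on multiples of
$$(da,db,dz)=\Big(-\frac{162}{284},\frac{225}{284},1\Big),$$
where they equal $108$. On this vector $d\Omega=360\,da+396\,db+648>756$. So all the $d\dot\theta_j$ equal $d\Omega-108>0$, the Hessian is invertible, and $c_*=108/(d\Omega-108)$.

It remains to check that $\big|d|\mathfrak m|\big|\le72$ on this vector. For the two pairs of Lemma 2.1, $d(36ab)$ and $d(9b^2)$ lie between $0$ and $37$. For the other pairs, $|\mathfrak m|$ is $O(z^{3/2})$, or it is $z\sqrt{I_jI_l}$ times a constant at most $36$, with $j,l\in\mathcal A$. As $I_j,I_l\le2$, the bound follows. ∎

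We denote the tori by $\mathcal U(\omega,\varphi)$. After a time shift of size $O(1)$ and a rotation, the two homoclinic orbits lift to solutions $\Gamma_\pm(s;\omega)$ such that
$$\Gamma_\pm(s;\omega)=\begin{cases}\mathcal U(\omega,s\omega)+O(e^{-c|s|}),&s\le0,\\ \mathcal U(\omega,s\omega+\gamma_\pm(\omega))+O(e^{-c|s|}),&s\ge0.\end{cases}\tag{4.1}$$
These estimates can be differentiated in $\omega$, at the cost of a power of $\delta^{-1}$.

## 5. Concatenation of orbits

A *chord* of length $T$ is an orbit $w=(u_0,\dots,u_T)$ of $\Phi_\nu$ in $\mathcal B_\rho$ whose two ends are real. In this section subscripts denote time steps. The reverse $\bar w=(\mathsf Ru_T,\dots,\mathsf Ru_0)$ is again a chord, and $w\bar w$ is a periodic orbit.

### 5.1. Linear estimates

A *string* is a sequence $A=(A_0,\dots,A_{T-1})$ of real-linear symplectic operators on $L^2$, bounded together with their inverses by a fixed constant. The string of a chord is $A_l=D\Phi_\nu(u_l)$. That of the reversed chord is
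$$\bar A=(\mathsf RA_{T-1}^{-1}\mathsf R,\dots,\mathsf RA_0^{-1}\mathsf R).$$
Write $A\bar A=(A_0,\dots,A_{2T-1})$, $M=A_{2T-1}\cdots A_0$ and $\operatorname{Im}v=(v-\mathsf Rv)/2$. On sequences, with the $\ell^2$ norm, define
$$\mathcal D_Av=\big((v_{l+1}-A_lv_l)_{l<T},\ \operatorname{Im}v_0,\ \operatorname{Im}v_T\big),$$
$$\mathcal P_A(\zeta)v=\big((v_{l+1}-A_lv_l)_{l<2T},\ \zeta v_0-v_{2T}\big).$$
The second operator acts on the complexification of $L^2$. Its elements are pairs $v=(\xi,\eta)$, the original space being $\{\eta=\bar\xi\}$. Since $M$ is symplectic, it preserves the Krein form $[v]=\|\xi\|^2-\|\eta\|^2$. The resolvent $(\zeta-M)^{-1}$ is a block of $\mathcal P_A(\zeta)^{-1}$.

**Definition 5.1.** Let $G\ge T$ be large. A string, or a chord with this string, is *$G$-good* if:

1. $\|\mathcal D_A^{-1}\|\le G$, and $\|\mathcal P_A(\zeta_0)^{-1}\|\le G$ for some $\zeta_0$ of modulus one;
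2. the spectrum of $M$ consists of three sets $E_+$, $E_-=\overline{E_+}$ and $E_0$, at mutual distances at least $1/G$, whose spectral projections $P_+,P_-,P_0$ have norms at most $G$;
3. $P_0$ has rank $14$, and $\pm[v]\ge\|v\|^2/G$ on the range of $P_\pm$.

By (3), $M$ is unitary on the range of $P_\pm$ for the form $\pm[\cdot]$. In particular $E_\pm$ lie on the unit circle.

**Lemma 5.2.** *There is an absolute $C$ such that the following holds for every $G$-good string $A$.*

1. *If $\frac12\le|\zeta|\le2$ and $\operatorname{dist}(\zeta,\operatorname{spec}M)\ge d$, with $0<d\le1$, then $\|\mathcal P_A(\zeta)^{-1}\|\le(G/d)^C$.*
2. *Suppose that a string $A'$ of the same length satisfies Definition 5.1(1) with the same $\zeta_0$ and a constant $G'\ge2G$. If $\|(\zeta_0-M')^{-1}-(\zeta_0-M)^{-1}\|\le G^{-C}$, then $A'$ is $G'$-good.*

*Proof.* Let $R_0=(\zeta_0-M)^{-1}$, so that $\|R_0\|\le G$ and
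$$(\zeta-M)^{-1}=R_0\big(1+(\zeta-\zeta_0)R_0\big)^{-1}.\tag{5.1}$$
On the ranges of $P_\pm$, unitarity bounds the resolvent by $G/d$. On the range of $P_0$, the $14\times14$ matrix $1+(\zeta-\zeta_0)R_0$ has norm at most $4G$. Its eigenvalues $(\zeta-\lambda)/(\zeta_0-\lambda)$ have modulus at least $d/4$. Cramer's rule then bounds the resolvent by a power of $G/d$.

Now $\mathcal P_A(\zeta)-\mathcal P_A(\zeta_0)$ involves only $v_0$. The resolvent identity therefore expresses $\mathcal P_A(\zeta)^{-1}$ through $\mathcal P_A(\zeta_0)^{-1}$ and $(\zeta-M)^{-1}$. This proves (1).

For (2), formula (5.1) shows that the resolvents of $M$ and $M'$ differ by at most $G^{-10}$ at the points of the annulus at distance at least $1/(8G)$ from $\operatorname{spec}M$. Surround $E_\pm$ by a union of $O(G)$ discs of radius $1/(4G)$, and integrate over its boundary. The projections for $M'$ differ from $P_\pm$ by $O(G^{-10})$. The signs of the form and the rank of $1-P_+-P_-$ are therefore preserved. ∎

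For odd $m$, let $A^{[m]}=A\bar AA\cdots A$, with $m$ factors. The operator $M$ of this string is $M^m$.

**Lemma 5.3.** *There are absolute constants $C_1,C_2\ge1$ with the following property. If $A$ is the string of a $G$-good chord and $Y=G^{C_1}$, then $A^{[m]}$ is $Y^{C_2}$-good for some prime $m\in[Y,2Y]$.*

*Proof.* **Step 1: counting eigenvalues.** Apply Lemma 3.2 with $\kappa=2$ along the periodic orbit. Let $\lambda_\infty=\exp(-i\sum_{l<2T}\vartheta_0(u_l))$ and $r_\pm=(\zeta_0-\lambda_\infty^{\pm1})^{-1}$. Since $\vartheta_1=0$, the multiplier equals $e^{-i\vartheta_0}$ up to $O(N^{-2})$.

A Neumann series for $\mathcal P_A(\zeta_0)$ then shows that, for every $N\ge G$, the operator $(R_0-r_+)(R_0-r_-)$ is within $CG^3N^{-2}$ of an operator of rank at most $4N+2$. On the infinite-dimensional range of $P_+$ this operator is normal for $[\cdot]$. Hence $E_+$ contains one of $\lambda_\infty^{\pm1}$, say $\lambda_\infty$, and the other lies in $E_-$. For $\lambda\in E_+$, the corresponding spectral value has modulus at least $|\lambda-\lambda_\infty|/(16G)$. It follows that
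$$\#\{\lambda\in E_+:|\lambda-\lambda_\infty|>\eta\}\le G^C\eta^{-1/2},\qquad 0<\eta<1.\tag{5.2}$$

**Step 2: choosing the prime.** Points of $E_0$ at distance more than $1/(2G)$ from the circle stay that far under powers. Project the other points of $E_0$ radially to the circle. Identify the circle with $\mathbb R/\mathbb Z$, and write $|\cdot|_{\mathbb T}$ for the distance to $0$.

Let $\mathcal S=E_+$, and let $\mathcal S'$ be the union of $E_-$ and the projected points. These sets are at distance at least $1/(20G)$. Let $\alpha_\infty,\alpha'_\infty$ correspond to $\lambda_\infty,\bar\lambda_\infty$. If $C_1$ is large, (5.2) shows that each set has at most $Y^{0.01}\eta^{-1/2}$ points farther than $\eta$ from its distinguished point.

We use the following remark. If $0<\eta<|\alpha|_{\mathbb T}$, then $|m\alpha|_{\mathbb T}\le\eta$ for only $O(1+\eta Y)$ primes $m\le2Y$. Indeed, consider the lattice points in the parallelogram $|m|\le2Y$, $|m\alpha-a|\le\eta$. If they are not collinear, their number is $O(\eta Y)$ by Pick's theorem. Otherwise they are multiples of a single point $(q,a)$ with $q\neq\pm1$, and at most one has a prime abscissa.

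We discard primes in four stages.

(a) Discard $m$ if $|m(\alpha_\infty-\alpha'_\infty)|_{\mathbb T}\le Y^{-0.02}$. This removes $O(Y^{0.98})$ primes. Call a point *far* if it is more than $Y^{-1.02}/8$ from its distinguished point. There are $n_1=O(Y^{0.52})$ far points. If neither $\alpha\in\mathcal S$ nor $\alpha'\in\mathcal S'$ is far, then $|m(\alpha-\alpha')|_{\mathbb T}\ge Y^{-0.02}/2$.

(b) Discard $m$ if $|m(\alpha-\alpha'_\infty)|_{\mathbb T}\le Y^{-0.54}$ for a far point $\alpha\in\mathcal S$, or symmetrically. This removes $O(Y^{0.52+0.46})$ primes. It settles the pairs made of a far point and a point within $Y^{-1.54}/8$ of its distinguished point. Only $n_2=O(Y^{0.78})$ points are not that close.

(c) Discard $m$ if $|m(\alpha-\alpha')|_{\mathbb T}\le Y^{-4}$ for one of the remaining pairs. Choose one such pair for each of these primes. Then $\alpha-\alpha'=a/m+O(Y^{-5})$, where $m\nmid a$. Different primes thus give different pairs.

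The chosen pairs form two bipartite graphs with parts of sizes at most $n_1$ and $n_2$. These graphs have no $4$-cycle. Indeed, an alternating sum of four such fractions is not an integer and has denominator at most $16Y^4$, so it cannot be within $O(Y^{-5})$ of an integer. By the Kővári–Sós–Turán bound there are $O(n_1\sqrt{n_2}+n_2)=O(Y^{0.91})$ edges.

(d) Discard $m$ if a point of $E_0$ is within $Y^{-3}$ of an $m$-th root of unity other than $1$. Each point removes at most one prime.

There are at least $cY/\log Y$ primes in $[Y,2Y]$, so one remains. For it, the sets $E_+^m,E_-^m,E_0^m$ are at mutual distances at least $Y^{-5}$. Thus $M^m$ satisfies Definition 5.1(2) and (3), with the same projections. As $E_\pm^m$ are conjugate, they are also at distance at least $Y^{-5}/2$ from $1$. Together with (d), this shows that all $m$-th roots of unity other than $1$ are at distance at least $Y^{-7}$ from $\operatorname{spec}M$.

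**Step 3: the inverses.** Take $\zeta_0'$ on the circle at distance exactly $Y^{-5}/2$ from $E_+^m$. Decompose sequences under the shift by $2T$. This reduces $\mathcal P_{A^{[m]}}(\zeta_0')$ to the operators $\mathcal P_A(z)$ with $z^m=\zeta_0'$. These $z$ are at distance at least $Y^{-7}$ from $\operatorname{spec}M$, so Lemma 5.2 applies.

For $\mathcal D_{A^{[m]}}$, absorb the boundary data into the source and extend by reflection. We obtain the $2mT$-periodic problem with the symmetry $v_{-l}=\mathsf Rv_l$. Split the source into its $2T$-periodic mean and the rest; both parts are symmetric. The first part is solved uniquely by $\mathcal D_A^{-1}$. The second is solved uniquely by the operators $\mathcal P_A(z)^{-1}$ with $z^m=1\ne z$, and its solution is symmetric by uniqueness. All bounds are absolute powers of $Y$. ∎

Let $\mathcal N_A$ be the *boundary operator*, which sends $(\operatorname{Im}v_0,\operatorname{Im}v_T)$ to $(v_0,v_T)$ when $v_{l+1}=A_lv_l$. It is a block of $\mathcal D_A^{-1}$.

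**Lemma 5.4.** *Let $A,A^1,\dots,A^m$ be strings of length $T$ with $\|\mathcal D^{-1}\|\le G$. Suppose that $A^{[m]}$ is $G$-good and that $\|\mathcal N_{A^i}-\mathcal N_A\|\le G^{-C}$, where $C$ is a large absolute constant. Then $A^1\bar A^2A^3\cdots A^m$ is $G^4$-good.*

*Proof.* Consider $\mathcal D$ or $\mathcal P(\zeta_0)$ for a concatenation. On each piece, a solution is determined by the source and by its imaginary parts at the two ends. The problem is therefore equivalent to matching the real parts at the junctions. This is a linear system for the imaginary parts. It couples only neighbouring junctions, and its coefficients are blocks of the boundary operators.

For $A^{[m]}$ this system has an inverse of norm $O(G)$, because a mismatch at a junction is a particular source term. For the new string its coefficients change by $O(G^{-C})$. So the inverses of $\mathcal D$ and $\mathcal P(\zeta_0)$ exist and are $O(G^3)$, and $(\zeta_0-M)^{-1}$ changes by $O(G^{4-C})$. Apply Lemma 5.2(2). ∎

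### 5.2. The first generation of chords

**Proposition 5.5.** *There is an absolute $C_3\ge3$ with the following property. Let $\delta$ be small, $n\ge\delta^{-C_3}$, $T=n^2$ and $0<|\nu|\le T^{-C_3}$. Then, for some $\mu$, at least $c2^n$ words $\sigma\in\{-1,1\}^n$ have a $T^{C_3}$-good chord of length $T$ with $|u_l|_2\le B-1$. Along this chord, at the slow times $s=ls_0$, the modes outside $\mathcal A$ are $O(\delta)$ in $\mathcal X_2$, and*
$$I=I^*+\frac r2\sum_{i=1}^n\sigma_i\,\beta\big(3(s-\hat s_i)\big)+O(\delta),\qquad \hat s_i=(i-\tfrac12)ns_0+O(1).\tag{5.3}$$

*Proof.* We write $O^*$ for a bound whose constant is at most $\delta^{-C}$, with $C$ absolute. If $C_3$ is large, all such constants are at most $n^{1/4}$. Put $S=Ts_0$.

**Step 1: an approximate chord.** Fix $\sigma$, and let $\varphi^i=\sum_{i'\le i}\gamma_{\sigma_{i'}}(\omega)$. Divide $[0,S]$ into $n$ equal intervals. Choose $t_i$ within $O(1)$ of the centre of the $i$-th interval, so that the first component of $t_i\omega+\varphi^{i-1}$ lies in $2\pi\mathbb Z$. On this interval let $\xi(s)$ be $\Gamma_{\sigma_i}(s-t_i;\omega)$, rotated by the other five components. By (4.1), the jumps of $\xi$ are $O(e^{-cn})$.

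Fix $\ell\in\mathbb Z^6$ with $2\pi\ell/S$ nearest to the centre of the ball of frequencies. For $\alpha\in[0,1]$, impose
$$S\omega+\varphi^n(\omega)=\alpha e+2\pi\ell .$$
Since $\varphi^n=O^*(n)$ in $C^1$, this equation has a solution in the ball, and
$$\partial_\alpha\omega=S^{-1}\big(e+O^*(1/n)\big).\tag{5.4}$$
We let the $t_i$ depend continuously on $\alpha$, and we set $\mu=\alpha/S$. Up to $O(e^{-cn})$, the values of $e^{i\mu s}\xi(s)$ at $s=ls_0$ form a chord of $\Phi_0$. We study its string using the blocks of Section 3.3.

**Step 2: the internal block.** Let $V_1$ be the span of the Hamiltonian fields of $F_1,\dots,F_6$, and let $V_2=\ker dF$. The reduced field does not vanish, so $V_1\subset V_2$ have dimensions $6$ and $8$. The linearized flow is the identity on $V_1$, in the basis given by these fields. It is also the identity on $\mathbb C^\Lambda/V_2$, in the coordinates $dF$.

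On $V_2/V_1$ it is the transverse linearization of the reduced flow. By Proposition 4.2, the stable and unstable lines give an exponential dichotomy along each homoclinic orbit, with a fixed rate and constants $O^*(1)$. Both lines converge exponentially to those of the periodic orbit. After a change of size $O^*(e^{-cn})$ at the junctions, the string is therefore block triangular. Its diagonal blocks are the identity, a hyperbolic block, and the identity. At the two ends, $\mathsf R$ acts as $-1$ on $V_1$ and as $1$ on $\mathbb C^\Lambda/V_2$, and it exchanges the stable and unstable lines.

Solving the three blocks successively gives
$$\|\mathcal P(\zeta)^{-1}\|\le T^C\qquad\text{for }\tfrac12\le|\zeta|\le2,\ |\zeta-1|\ge 1/T .\tag{5.5}$$

For $\mathcal D$, the boundary data at each end are the $V_1$-component and the difference of the stable and unstable components. Prescribe $dF(v_0)$ provisionally. This determines $dF(v_l)$ for all $l$. The dichotomy and its two boundary conditions then determine the hyperbolic components. The condition at $l=0$ determines the $V_1$-component.

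It remains to invert the $6\times6$ matrix which sends $dF(v_0)$ to the final $V_1$-component in the homogeneous problem. The derivatives $\partial_\omega\xi$, taken without imposing the closing equation, solve this problem up to $O^*(e^{-cn})$. They start at the real vectors $\partial_\omega\mathcal U(\omega,0)$. Their final imaginary part is $\partial_\varphi\mathcal U\,(S+\partial_\omega\varphi^n)$, where $\partial_\omega\varphi^n=O^*(n)$. So the matrix is invertible, and $\|\mathcal D^{-1}\|\le T^C$.

**Step 3: the other blocks.** Their propagators $U(s)$ are unitary. We claim that, for $U=U(S)$,
$$c_*/5\le iU^{-1}\partial_\alpha U\le3c_* .\tag{5.6}$$
We use the form (3.4); the scalar blocks are treated in the same way. The values of $\chi$ at the two ends do not depend on $\alpha$, up to exponentially small errors. We have
$$iU^{-1}\partial_\alpha U=\int_0^SU(s)^{-1}\,\partial_\alpha\mathcal H\,U(s)\,ds .$$
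The matrix $\mathcal H$ is invariant under rotations. On a torus it thus depends only on $\mu$, on $\omega$ and on the first angle.

Between $t_i$ and $t_{i+1}$ this angle is $s\omega_1+\varphi^i_1$. Write its $\alpha$-derivative as $\omega_1\varrho(s)$. By (5.4), and because $e_1=0$, the supremum and the total variation of $\varrho$ are $O^*(1/n)$. Lemma 4.3 gives $\partial\dot\chi=O(\delta)$. Together with (4.1) and (5.4), it therefore yields
$$\partial_\alpha\mathcal H=S^{-1}\mathcal H_1(s)+\varrho\,\dot{\mathcal H}+S^{-1}O^*\Big(\frac1n+\sum_ie^{-c|s-t_i|}\Big),\qquad \frac{c_*}4\le\mathcal H_1\le2c_* .$$
The last term contributes $O^*(1/n)$ to the integral. So does the second, after an integration by parts, since $U^{-1}\dot{\mathcal H}U=\frac d{ds}(U^{-1}\mathcal HU)$. This proves (5.6).

On these blocks $M=U^{\mathsf T}U$. By (5.6), the arguments of its eigenvalues all decrease with $\alpha$, at speeds bounded above and below. There are boundedly many eigenvalues, since the scalar blocks are identical. Hence a fixed finite grid in $[0,1]$ contains an $\alpha$ for which
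$$|\lambda\lambda'-1|\ge c\qquad\text{for all eigenvalues }\lambda,\lambda'.$$
The spectrum of $U^{\mathsf T}U$ is then separated from its conjugate and from $1$. Also $U-\bar U=\bar U(U^{\mathsf T}U-1)$ has a bounded inverse, which gives $\|\mathcal D^{-1}\|\le T^C$ on these blocks.

**Step 4: an exact chord.** Take for $E_+$ the spectrum of $U^{\mathsf T}U$, and for $E_0$ that of the internal block. By Steps 2 and 3, the string is $T^C$-good, with $C$ independent of $C_3$. At least $c2^n$ words share the same $\alpha$, and hence the same $\mu$.

The operator $\mathcal D$ is the direct sum of a block on finitely many modes and of identical scalar blocks. Its inverse is therefore bounded by a power of $T$ on $\mathcal X_2$ as well. By Lemma 3.1, the approximate chord has error $O(|\nu|+e^{-cn})$ for $\Phi_\nu$. If $C_3$ is large, the contraction principle gives an exact chord within $T^C(|\nu|+e^{-cn})$ of it. This chord is good by Lemma 5.2(2). Formula (5.3) follows from Proposition 4.2. ∎

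### 5.3. The inductive step

Let $C_4=\max(C_3,4C_2+1)$.

**Proposition 5.6.** *Let $T$ be larger than an absolute constant, and let $\frac32\le\rho\le2$. Let $W$ be a finite family of $T^{C_4}$-good chords of length $T$, with $|u_l|_\rho\le B-\frac12$. Then there are a subfamily $W'$ with $\#W'\ge e^{-T^{1/4}}\#W$ and an odd $m\ge T$ with the following property.*

*For all $w_1,\dots,w_m\in W'$ there is an $(mT)^{C_4}$-good chord of length $mT$ which stays within $1/T$ of $w_1\bar w_2w_3\cdots w_m$ in $\mathcal X_{\rho-21/\log T}$.*

*Proof.* Put $Y=T^{C_4C_1}$, $G=Y^{C_2}$, $N=\lceil T^{1/20}\rceil$ and $\rho_1=\rho-1/\log T$. We use Lemma 3.2 in $\mathcal B_{\rho_1}$. We take for $\kappa$ an absolute constant so large that $N^{-\kappa}$ is smaller than every negative power of $G$ needed below.

**Step 1: classification.** Conjugate the string of a chord by the operators $Q(u_l)$. At the ends $Q$ commutes with $\mathsf R$, so the boundary conditions are preserved. Up to $O(G^2N^{-\kappa})$, the boundary operator is then determined by:

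* the endpoints $u_0,u_T$;
* the boundary operator of the low block of $(\Delta(u_l))_l$, a matrix with $O(N^2)$ entries of size $O(G)$;
* the sums $\sum_l\vartheta_j(u_l)$ for $0\le j\le\kappa$, which are $O(T)$.

Its Lipschitz constant with respect to these data is $O(G^2)$. For the sums, this holds because a small relative change of the product of the scalar multipliers can be placed in the last factor.

Sort the chords according to their endpoints, with precision $e^{-T^{1/10}}$ in $\mathcal X_{\rho_1}$. Only $O(T^{1/10}\log T)$ Fourier coefficients matter here. Sort them also according to the other data, with precision a large negative power of $G$. The number of classes is at most
$$\exp\big(CT^{1/5}\log T+CN^2\log T\big)\le e^{T^{1/4}} .$$
Let $W'$ be the largest class. Choose $m$ by applying Lemma 5.3 to one of its members. By Lemma 5.4, the string of every concatenation $w_1\bar w_2\cdots w_m$ is $G^4$-good.

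**Step 2: closing the gaps.** At each junction keep the first point of the next piece. The resulting sequence $(u_l)$ has real ends, and
$$|u_{l+1}-\Phi_\nu(u_l)|_{\rho_1}\le e^{-T^{1/10}} .$$
Conjugate its operator $\mathcal D$ by the $Q(u_l)$. The result is within $O(N^{-\kappa})$ of $\mathcal D_\Delta$, both in $L^2$ and in $|\cdot|_*$. Hence $\mathcal D_\Delta^{-1}$ is $O(G^4)$ in $L^2$.

The weight of $|\cdot|_*$ is constant on each block of $\Delta$. So $\mathcal D_\Delta^{-1}$ is $O(G^6)$ in $|\cdot|_*$, with the supremum norm in $l$. The same follows for $\mathcal D^{-1}$. With $\rho'=\rho_1-1/\log N$ we have $|v|_{\rho'}\le|v|_*\le e^{2N}|v|_{\rho'}$, and therefore
$$\|\mathcal D^{-1}\|\le e^{3N}\quad\text{on }\mathcal X_{\rho'} .$$
Since $e^{6N-T^{1/10}}$ is small, the contraction principle gives an exact chord within $e^{4N-T^{1/10}}$ of $(u_l)$. This distance is smaller than any fixed negative power of $G$. By Lemma 5.2(2) the new chord is $2G^4$-good, and $2G^4\le(mT)^{C_4}$. ∎

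## 6. Proof of Theorems 1.1 and 1.2

### 6.1. Proof of Theorem 1.1

Take $\delta=\varepsilon$, $n=\lceil\varepsilon^{-C_3}\rceil$ and $T_0=n^2$. If $C_0$ is large, Proposition 5.5 applies and gives $\mu$ and a family $W_0$. We fix this $\mu$.

Iterating Proposition 5.6, we obtain families $W_i$ of chords of lengths $T_i$, with $T_{i+1}\ge T_i^2$. The total loss in $\rho$ is at most $42/\log T_0<1/2$. The total displacement is at most $2/T_0\le\varepsilon$. The iteration can thus be continued indefinitely.

Each chord of $W_i$ carries a word of length $p_i=T_i/n$. It is obtained by concatenating the words of the pieces, those of reversed pieces being read backwards. These words are distinct. As $\beta$ is even, (5.3) holds along every chord with its own word. Since $\#W_{i+1}\ge(e^{-T_i^{1/4}}\#W_i)^{T_{i+1}/T_i}$, we have
$$\frac{\log\#W_i}{p_i}\ge\log2-\frac Cn-\sum_{l\ge0}nT_l^{-3/4}\ge\log 2-Cn^{-1/2}\ge(1-\varepsilon)\log2 .\tag{6.1}$$

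A chord followed by its reverse gives a periodic solution of (3.1), and hence a solution of (1.1) with periodic actions. By Lemma 3.1, the description (5.3) extends to the times between the steps. Put $\tau=n|\nu t_\nu|$ and shift the origin of time. The solution then satisfies the conclusions of the theorem, with a sequence $\sigma$ of period $2p_i$. For the focusing sign the slow time runs backwards, which only reverses the sequences. All these solutions are uniformly bounded in $\mathcal X_{3/2}$, and so are their remainders $q$.

Let $\Sigma$ be the closure of the set of all shifts of these periodic sequences. It has at least $\#W_i$ words of length $p_i$, so (6.1) bounds its entropy from below.

Given $\sigma\in\Sigma$, take shifted periodic sequences converging to $\sigma$, and the correspondingly translated solutions. The embedding $\mathcal X_{3/2}\subset\mathcal X_1$ is compact. Along a subsequence, the solutions therefore converge in $\mathcal X_1$ locally uniformly in time, and each $s_i$ converges. The limit is the required global solution. ∎

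### 6.2. Proof of Theorem 1.2

We use Section 3.3 with $\mathcal A$ in place of $\Lambda$ and with $\mu=0$. There are now two blocks (3.4). On a beating torus their coefficients are periodic, with the frequency $\omega_{\rm p}$ of the pendulum. Let $\pm\lambda_1,\pm\lambda_2$ be the Floquet frequencies of their traceless parts. Let $\omega_j$ and $\bar\Omega$ be the means of $\dot\theta_j$ and $\Omega$, and put
$$\varpi=(\omega_{\rm p},\omega_0,\omega_1,\omega_3,\bar\Omega,\lambda_1,\lambda_2).$$

**Lemma 6.1.** *For almost every beating torus there is $c>0$ such that $|\ell\cdot\varpi|\ge c|\ell|^{-7}$ for all $\ell\in\mathbb Z^7\setminus\{0\}$.*

*Proof.* By [KM], this inequality holds almost everywhere for any seven linearly independent real analytic functions on a connected open set. It suffices to exclude a linear relation with constant coefficients on an open set of tori.

The functions $\cos(2\pi\lambda_i/\omega_{\rm p})$ are analytic. Analytic continuation thus changes $\lambda_i$ at most into $\pm\lambda_i$ plus a multiple of $\omega_{\rm p}$. A nontrivial relation would therefore continue to one on the three-parameter family of centres $\psi=0$ of the pendulum. There $\mathcal H$ is constant. With $d=\omega_3-\omega_1$ we have $\omega_4-\omega_0=2d$, and
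$$\lambda_1^2=\tfrac94d^2+36^2I_0I_1I_3I_4,\qquad\lambda_2^2=4d^2+81I_0^2I_4^2 .$$
At the symmetric centres $I_1=I_3=a$, $I_0=I_4=b$, we have $d=0$ and
$$\omega_{\rm p}^2=108a^2(3a^2+28ab+76b^2),\qquad\Omega=54a^2+144ab+54b^2,$$
$$\Omega-\omega_1=24a^2+18ab,\qquad\Omega-\omega_0=-9a^2+36ab+24b^2 .$$

Let $z=I_0+I_4$. In the variable $I_0/z$ these centres remain nondegenerate down to $z=0$. Near a symmetric point with $z=0$, the quantities $I_1+I_3$, $d$ and $z$ are analytic coordinates on the family, and the first five frequencies are analytic. To first order in $(d,z)$, however, $\lambda_1$ and $\lambda_2$ equal $(\frac94d^2+cz^2)^{1/2}$ and $2|d|$, with $c>0$. No nontrivial combination of these is linear, so the relation does not involve $\lambda_1,\lambda_2$.

On the symmetric centres, $\omega_{\rm p}$ is not a polynomial, and the three quadratic forms above are independent. The relation would thus reduce to $d\equiv0$, which is false. ∎

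Fix such a torus. We use Bambusi's normal form theorem [B], in the following form. On a fixed ball of $H^1$ there is an analytic canonical map, $O(\nu)$-close to the identity, which transforms the Hamiltonian into
$$H_0+\tfrac\nu3Z_\nu+R,\qquad H_0=\sum j^2|\xi_j|^2 .$$
Here $Z_\nu$ commutes with $H_0$, and the vector fields of $Z_\nu-Z$ and of $R$ are $O(\nu)$ and $O(e^{-c/|\nu|})$ on a complex ball. The linear flow preserves $\mathcal T$. After removing it, we are left with the flow of $Z_\nu$ in slow time, up to an exponentially small error.

Take analytic action-angle variables $(L,\varphi)$ near $\mathcal T$ in $\mathbb C^{\mathcal A}$. Let $L^0$ be the initial value of $L$; it is within $O(\eta)$ of the value on $\mathcal T$. Write $L=L^0+\eta^2y$, write the other modes as $\eta w$, and divide the Hamiltonian by $\eta^2$.

Next apply the unitary Floquet transformation of $\mathcal T$, which is defined on a finite cover of the torus. Complete it to a symplectic map by a translation of $y$ of size $O(\|w\|_{L^2}^2)$. Since $|\nu|\le\eta^3$, the Hamiltonian becomes
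$$\varpi\cdot\mathcal J+f,\qquad\mathcal J=\big(y,\ \|w\|_{L^2}^2,\ |w_{-1}|^2-|w_5|^2,\ |w_{-2}|^2-|w_6|^2\big).$$
The field of $f$ is analytic and $O(\eta)$ on a complex neighbourhood of any fixed ball in $(y,w)\in\mathbb R^4\times H^1$.

The functions $\mathcal J$ generate an analytic action of $\mathbb T^7$, and we average over it as in [P]. Let $K=\lfloor\eta^{-1/16}\rfloor$. Perform $K$ Lie transforms. Each removes the harmonics $0<|\ell|\le K$ and shrinks the domain by $c/K$. By Lemma 6.1, the generating field is at most $CK^{14}$ times the field to be removed. By Cauchy's inequality, each step therefore gains a factor $C\eta K^{15}\le\frac12$. The harmonics $|\ell|>K$ are kept, and they are $O(e^{-cK})$ on the final real domain. The total change of variables is $o(1)$.

Consequently $\mathcal J$ varies by $o(1)$ for slow times $|s|\le\exp(\eta^{-1/20})$, as long as $(y,w)$ stays in the chosen ball. So does $\eta^{-2}H_0$, and
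$$\eta^{-2}H_0=\text{const}+\sum j^2|w_j|^2+O\big(|y|+\|w\|_{L^2}^2\big).$$
This bounds $|y|+\|w\|_{H^1}$ by a constant independent of the radius of the ball. A continuity argument completes the proof. ∎
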